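\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\DD}{\mathcal{D}}

\title{A QPTAS for Directed Steiner Tree on Planar and Minor-Free Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \textsc{Directed Steiner Tree} (DST) on digraphs whose underlying undirected graph is planar or excludes some fixed minor. An instance consists of an $n$-vertex digraph with nonnegative arc costs, a root $r$, and $k$ terminals. The task is to find a cheapest set of arcs that contains a directed path from $r$ to every terminal.

We give a quasi-polynomial time approximation scheme (QPTAS) for DST on every proper minor-closed class. To our knowledge, the best previous ratio for planar digraphs was $O(\log k)$, even in quasi-polynomial time, and for an arbitrary excluded minor nothing was known beyond the bounds for general digraphs. The same separators also give a polynomial-time polylogarithmic approximation on minor-free digraphs.
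\end{abstract}

\section{Introduction}

Planar graphs, and more generally graphs that exclude a fixed minor, are standard models of transport and communication networks. Such networks often have one-way links or asymmetric costs. We call a digraph $G=(V,E)$ \emph{planar} or \emph{$K_h$-minor-free} if its underlying undirected graph is. Each arc $e$ has a rational cost $c_e\ge 0$, and $c(F)$ denotes the total cost of an arc set $F$.

Undirected network design on these classes is well understood. \textsc{Steiner Tree} is NP-hard on planar graphs \cite{GJ}. It has approximation schemes on planar graphs \cite{BKM}, on minor-free graphs (a QPTAS is in \cite{CA}), and on unit disk graphs \cite{KM}. Planar metrics also embed into graphs of logarithmic treewidth with distortion close to one \cite{Le}. These methods need symmetric distances: a connection makes a short detour to a portal and then comes back.

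An instance of DST specifies a digraph $G$, a root $r\in V$, and a set $T$ of $k\ge2$ terminals, all reachable from $r$. We seek a cheapest arc set in which $r$ reaches every terminal. On general digraphs the ratio $O(\log^2k/\log\log k)$ is achievable in quasi-polynomial time \cite{GLL,GN}, improving on \cite{Charikar}, and the problem is hard to approximate within $\log^{2-\eps}k$ \cite{HK}. For planar digraphs, Friggstad and Mousavi \cite{FM} gave an $O(\log k)$-approximation and left the extension to minor-free digraphs open. Chekuri et al.\ \cite{CJKZZ} bounded the planar integrality gap by $O(\log^2k)$ and obtained a polylogarithmic ratio for any number of roots. A constant ratio is known for quasi-bipartite minor-free instances \cite{FMq}. We know of no earlier $o(\log k)$-approximation for all planar digraphs, even in quasi-polynomial time.

We prove the following.

\begin{theorem}\label{thm:main}
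For every fixed $h$ there is a deterministic algorithm that, given $\eps\in(0,1]$ and an instance of DST on a $K_h$-minor-free digraph, finds a $(1+\eps)$-approximate solution in time $n^{O(\eps^{-2}\log^2n\log^3k)}$, times a polynomial in the input length.
\end{theorem}

In particular, planar DST is not APX-hard unless NP has quasi-polynomial time algorithms. We do not obtain a PTAS, or a constant ratio in polynomial time. In polynomial time we prove a weaker bound, which appears to be the first polylogarithmic one for an arbitrary excluded minor.

\begin{theorem}\label{thm:poly}
For every fixed $h$, DST on $K_h$-minor-free digraphs has a deterministic polynomial-time $O(\log^3k\log n)$-approximation. The guarantee holds against the flow relaxation.
\end{theorem}

Both theorems allow any number of roots, since adding a common parent of the roots increases $h$ by at most one.

Our plan comes from the QPTAS of Friggstad, Rezapour, Salavatipour and Sun \cite{FRSS} for facility location on unit disk graphs. They chop the graph into parts of small diameter and cut each part along shortest paths. These paths separate only partly, but the connections that leak across can be repaired cheaply enough to afford a logarithmic number of levels. In a digraph, a connection cannot return from a portal. We therefore buy the initial part of each separator path and let it feed whatever crosses there. The danger is that a path ends up feeding the very arcs that were supposed to feed it. The main new step prevents this by chopping along the unknown optimum, in the order in which it reaches its vertices, and passing this order to the subproblems.

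We use several other known ideas. Guessing a separator defined by a few elements of the optimum goes back to Adamaszek and Wiese \cite{AW}. Voronoi separators in planar graphs are due to Marx and Pilipczuk \cite{MP}, and Pilipczuk, van Leeuwen and Wiese \cite{PLW} combined them with sampling. Our radii are chosen by region growing \cite{LR,Seymour}. Our separator theorem uses tree--cotree duality \cite{Eppstein} and treats apices and vortices in the spirit of \cite{AG,DMW}.

\section{Preliminaries}

Throughout, $h$ is fixed and hidden constants may depend on it. The words \emph{connected} and \emph{component} refer to the underlying undirected graph. For $K\subseteq V$, let $d_K(u,v)$ be the cost of a cheapest directed path from $u$ to $v$ in $G[K]$. Write $d_K(Q,v)=\min_{u\in Q}d_K(u,v)$ and $d=d_V$.

A \emph{branching} is a forest in which every tree is directed away from its root. Given a branching $\Phi$, the \emph{root path} $P_w$ is the path of $\Phi$ from the root of the tree of $w$ to $w$. We write $P(W)$ for the set of vertices on the paths $P_w$, $w\in W$.

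We first delete the vertices that $r$ cannot reach. For each arc without a reverse arc, we add one whose cost exceeds the total cost of the original arcs. This changes neither the underlying graph nor the optimum. A solution that uses a new arc can be replaced by the set of all original arcs, which is cheaper. So we assume that $G$ is connected and that every connected induced subgraph is strongly connected.

\begin{definition}[chopping operation]\label{def:chop}
Let $K\subseteq V$ be connected. For $j=1,\dots,p$, choose a \emph{centre} $z_j$ in $K_j=K\setminus(C_1\cup\dots\cup C_{j-1})$ and a radius $s_j\ge0$. The \emph{cell} $C_j$ is $\{v\in K_j:d_{K_j}(z_j,v)\le s_j\}$, and we span it by a shortest-path tree of $G[K_j]$ rooted at $z_j$.

Let $U$ be the union of the cells. Choose $Q\subseteq K\setminus U$ with $U\cup Q\neq\emptyset$, and attach all other vertices of $K$ by a shortest-path forest of $G[K]$ grown from $U\cup Q$. The result is a spanning branching $\Phi$ of $G[K]$ whose roots are the centres and the vertices of $Q$.
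\end{definition}

Ties are broken by a fixed rule. A cell is determined by its centre and a farthest vertex, so for given $K$, $p$ and $|Q|$ there are $n^{O(p+|Q|)}$ outcomes. The next two standard lemmas will select the radii and the set $Q$.

\begin{lemma}\label{lem:radius}
Let $z$ be a vertex of a digraph, let $\rho>0$ and $m\ge1$, and let $F$ be an arc set with $c(F)\le m\rho$. There is a radius $s\le\rho\ln(1+2m)$ such that the set $C$ of vertices at distance at most $s$ from $z$ is left by at most $\frac12+c(F_C)/\rho$ arcs of $F$. Here $F_C$ is the set of arcs of $F$ with tail in $C$.
\end{lemma}
\begin{proof}
Let $\delta(u)$ be the distance from $z$ to $u$, and put
\[
g(s)=\frac{\rho}{2}+\sum_{(u,v)\in F}\min\bigl\{c_{uv},\ \max\{0,s-\delta(u)\}\bigr\}.
\]
This function is continuous and piecewise linear. An arc $(u,v)$ that leaves the ball of radius $s$ has $0\le s-\delta(u)<c_{uv}$. So the right derivative $g'(s)$ is at least the number of such arcs.

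If $g'(s)>g(s)/\rho$ held on all of $[0,\rho\ln(1+2m)]$, then $g$ would exceed $\frac\rho2(1+2m)\ge\frac\rho2+c(F)$ at the right end, which is impossible. Hence some $s$ in this interval has $g'(s)\le g(s)/\rho\le\frac12+c(F_C)/\rho$.
\end{proof}

\begin{lemma}\label{lem:net}
Let $K$ be connected, and let $\emptyset\ne K_0\subseteq K$ carry nonnegative weights of total at most $\omega>0$. For every integer $m\geq1$ one can find in polynomial time a nonempty $Q_0\subseteq K_0$ with $|Q_0|\le m$ such that, for every $w\in K$, the set
\[
\mathrm{Near}(w)=\{u\in K_0: d_K(u,w)<d_K(Q_0,w)\}
\]
has weight at most $\theta=\omega\ln(2n)/m$.
\end{lemma}
\begin{proof}
If $K_0$ has weight at most $\theta$, any single vertex will do. Otherwise, for each $w$, sort $K_0$ by distance to $w$ and let $N_w$ be the shortest initial segment of weight more than $\theta$. By averaging, for any family of these segments some vertex lies in at least a $\theta/\omega$ fraction of its members. After $m$ greedy choices at most $n(1-\theta/\omega)^m\le1/2$ segments are not hit, so all are hit. Then $\mathrm{Near}(w)$ is a proper initial segment of $N_w$.
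\end{proof}

\subsection{Starting point: the separator recursion of \cite{FM}}

The planar algorithm of \cite{FM} buys a balanced separator made of shortest paths from the root \cite{Thorup}. It turns the separator into a source and recurses. Each of the $O(\log k)$ levels may cost as much as the optimum.

Our separator paths will be much cheaper, but they will start far from the root. Their first vertices must then be reached by the subproblems, without circular dependencies. We express this by ranks.

\begin{definition}[ranked instance]
A \emph{ranked instance} on $G$ is a triple $I=(\sigma,T,\DD)$. The function $\sigma:V\to\mathbb Z_{\ge0}\cup\{\infty\}$ gives each vertex a \emph{rank}. Vertices of finite rank are \emph{sources}, and there is at least one. The set $T\subseteq V$ consists of terminals, and $\DD$ is a set of pairs $(t,b)$ with $t\in V$ and $b>\min\sigma$ an integer.

The \emph{demands} of $I$ are the pairs in $\DD$ and the pairs $(t,\infty)$ for $t\in T$. An arc set is \emph{feasible} if, for every demand $(t,b)$, it contains a path (possibly of length zero) to $t$ from a vertex of rank less than $b$. The least cost of a feasible set is $\opt(I)$.
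\end{definition}

DST is the case in which $\DD=\emptyset$ and $r$ is the only source. As $G$ is strongly connected, every ranked instance is feasible.

\begin{lemma}\label{lem:exact}
Every ranked instance has an optimum that is a branching $F$ with the following properties. Every root of $F$ is a source, and for every demand $(t,b)$ the vertex $t$ lies in a tree of $F$ whose root has rank less than $b$. An optimum can be computed in time $3^{|T|+|\DD|}$ times a polynomial.
\end{lemma}
\begin{proof}
Take any optimum and process the sources by increasing rank. From each source not yet visited, search along the arcs of the optimum through unvisited vertices. The search trees form a branching. A vertex reachable from a source $s$ ends up in a tree whose root has rank at most $\sigma(s)$, which gives the stated properties.

The Dreyfus--Wagner recurrence \cite{DW}, which is valid in digraphs, computes the cheapest tree from each vertex to each subset of the demand vertices. A dynamic program over subsets then finds the cheapest partition of the demands into groups, each served from one source of sufficiently small rank.
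\end{proof}

\subsection{Balanced Separators Made of Root Paths}

Call $S\subseteq V$ \emph{balanced} for $T$ if every component of $G-S$ contains at most $|T|/2$ vertices of $T$.

If $S$ is balanced and $|T|\ge2$, regard the components of $G-S$ and the terminals in $S$ as items, each weighted by its number of terminals. Take items in decreasing order of weight until their total reaches $|T|/3$. This partitions $V\setminus S$ into sets $V_1,V_2$ with no edge between them, and $T$ into sets $T_1,T_2$, such that
\[
T\cap V_j\subseteq T_j\quad\text{and}\quad |T_j|\le\tfrac23|T|\qquad(j=1,2).
\]
We call this the \emph{bisection} defined by $S$.

\begin{theorem}\label{thm:sep}
There is a constant $\gamma=\gamma(h)\ge1$ with the following property. For every $K_h$-minor-free $G$ and every $T\subseteq V$ there is a set $A$ of at most $\gamma$ vertices such that one of the following holds.
\begin{enumerate}
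\item[(i)] $A$ is balanced for $T$.
\item[(ii)] A component $K$ of $G-A$ contains more than half of $T$. Moreover, for every spanning branching $\Phi$ of $G[K]$ with $\mu$ trees, there is $W\subseteq K$ with $|W|\le\gamma\sqrt\mu$ such that $A\cup P(W)$ is balanced for $T$.
\end{enumerate}
The set $A$, and the set $W$ for a given $\Phi$, can be found in polynomial time.
\end{theorem}

The theorem holds for \emph{every} spanning branching, so we are free to choose $\Phi$ to suit the directed costs. The proof is in the Appendix.

\section{Proof of Theorem \ref{thm:main}}

If $\eps<1/n$, Lemma \ref{lem:exact} is fast enough, so assume $\eps\ge1/n$. Let $H=\max\{2,\lceil\log_{3/2}k\rceil\}$, and let $m$ be the least positive integer with
\begin{equation}\label{eq:m}
\sqrt m\ \ge\ \frac{6\gamma H\Lambda}{\eps},\qquad\text{where }\Lambda=1+\ln(1+2m)+\ln(2n).
\end{equation}
Then $m=O(\eps^{-2}\log^2k\log^2n)$.

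We first describe how an instance $I=(\sigma,T,\DD)$ with $|T|\ge2$ is divided in two. A \emph{split} consists of:
\begin{itemize}
\item a set $S$ that is balanced for $T$, with its bisection $V_1,V_2,T_1,T_2$;
\item a branching $B$ in $G$, whose vertex set we call $S_0$ and whose roots we call \emph{portals};
\item an ordering $x_1,\dots,x_\ell$ of the portals, and for each $x_i$ a finite value $a_i$ taken by $\sigma$;
\item an assignment of each pair in $\DD$ and each portal to side $1$ or side $2$.
\end{itemize}
Put $N=n+1$ and $\lambda_i=Na_i+i$. Define new ranks by
\[
\sigma'(v)=\begin{cases}\min\{N\sigma(v),\lambda_i\}&\text{if $v$ lies in the tree of $B$ rooted at $x_i$,}\\ N\sigma(v)&\text{if }v\notin S_0.\end{cases}
\]
The \emph{children} of the split are the ranked instances $I_j=(\sigma',T_j,\DD_j)$ for $j=1,2$. The set $\DD_j$ contains $(t,Nb)$ for each $(t,b)\in\DD$ on side $j$, and the \emph{portal demand} $(x_i,\lambda_i)$ for each portal on side $j$. Thus the vertices of $B$ become sources, and each portal has to be reached from a source of rank less than $\lambda_i$.

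\begin{lemma}\label{lem:sound}
For any split, if $F_1$ and $F_2$ are feasible for $I_1$ and $I_2$, then $F'=B\cup F_1\cup F_2$ is feasible for $I$.
\end{lemma}
\begin{proof}
We show by induction on $\sigma'(v)<\infty$ that $v$ is reachable in $F'$ from a vertex $s$ with $N\sigma(s)\le\sigma'(v)$. If $\sigma'(v)=N\sigma(v)$, take $s=v$. Otherwise $\sigma'(v)=\lambda_i$ and $x_i$ reaches $v$ in $B$. By its portal demand, $x_i$ is reachable from some $u$ with $\sigma'(u)<\lambda_i$, and induction applies to $u$.

Now let $(t,b)$ be a demand of $I$. One of the children reaches $t$ from a vertex $v$ with $\sigma'(v)<Nb$. Hence $t$ is reachable from some $s$ with $\sigma(s)<b$.
\end{proof}

A split is \emph{admissible} if $S=A\cup P(W)$ and $B$ is the union of the paths $P_w$, $w\in W_0$, and a set $A_0\subseteq A$ of isolated vertices, where $|A|\le\gamma$ and one of the following holds:
\begin{itemize}
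\item $W=W_0=\emptyset$; or
\item the root paths are taken in a branching obtained by chopping a component of $G-A$ with $p\le8m$ and $|Q|\le m$, and $|W|,|W_0|\le3\gamma\sqrt m$.
\end{itemize}
An admissible split has at most $4\gamma\sqrt m$ portals. If $|\DD|\le m$, all admissible splits can be listed in time $n^{O(m)}$. The heart of the proof is that one of them loses almost nothing.

\begin{lemma}\label{lem:main}
If $|T|\ge2$, $|\DD|\le m$ and $\opt(I)>0$, then some admissible split satisfies
\[
c(B)+\opt(I_1)+\opt(I_2)\le\Bigl(1+\frac{\eps}{2H}\Bigr)\opt(I).
\]
\end{lemma}

\subsection{Decomposition with Ranked Portals}

We now prove Lemma \ref{lem:main}. Let $F$ be an optimum as in Lemma \ref{lem:exact}, and put $\rho=\opt(I)/m$. The words parent, child, ancestor and descendant refer to $F$.

For $v\in V(F)$, let $a(v)$ be the rank of the root of its tree. Order $V(F)$ by listing the trees by nondecreasing root rank, with parents before children in each tree. Call this order $\prec$. Then $u\preceq v$ implies $a(u)\le a(v)$, and $a(t)<b$ for every demand $(t,b)$.

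Apply Theorem \ref{thm:sep} to $G$ and $T$ to get $A$ and, in case (ii), $K$. In case (i) we take all of $K,U,Q,W,W_0$ below to be empty and skip the chopping.

\paragraph{Fragments.} A \emph{fragment} is a component of $F-A$. Its first vertex under $\prec$ is its \emph{top}. The top is either a root of $F$ or a child of a vertex of $A$. In the second case we count the arc entering the top as an arc of the fragment. Distinct fragments have disjoint arc sets, and the vertices of a fragment lie in one component of $G-A$.

A fragment is \emph{major} if it costs at least $\rho$, or contains the vertex of a pair in $\DD$, or contains the parent of a vertex of $A$. The other fragments are \emph{light}. There are at most $m+|\DD|+\gamma\le3m$ major fragments. We will often use that
\begin{equation}\label{eq:closed}
\text{a light fragment contains all descendants of its vertices.}
\end{equation}

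\paragraph{Chopping along the optimum.} We chop $K$ as follows. As long as some vertex of a major fragment in $K$ is in no cell, let the next centre $z_j$ be the first such vertex under $\prec$. Choose its radius by Lemma \ref{lem:radius}, applied to $G[K_j]$ and the arcs of $F$ in $G[K_j]$. At the end, $U$ contains every major fragment in $K$, and
\begin{equation}\label{eq:order}
z_j\preceq u\qquad\text{for every vertex $u\in C_j$ of a major fragment.}
\end{equation}

\begin{claim}
The number $p$ of cells is at most $8m$.
\end{claim}
\begin{proof}
At most $3m$ centres are tops of fragments. Any other centre $z_j$ has its parent in the same fragment. The parent precedes $z_j$, so it lies in a cell $C_i$ with $i<j$. The arc from the parent to $z_j$ then lies in $G[K_i]$ and leaves $C_i$. The cells are disjoint, so by Lemma \ref{lem:radius} there are at most $p/2+c(F)/\rho=p/2+m$ such arcs in total. Hence $p\le4m+p/2$.
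\end{proof}

Next let $K_0$ be the set of tops of the light fragments in $K$, each weighted by the cost of its fragment. Let $Q_0$ be given by Lemma \ref{lem:net} with $\omega=\opt(I)$, or let $Q_0=\emptyset$ if $K_0=\emptyset$. Put $Q=Q_0\setminus U$. Since $K$ contains a terminal, it contains a fragment, so $U\cup Q\ne\emptyset$.

This completes the chopping, and gives a branching $\Phi$ with at most $9m$ trees. Theorem \ref{thm:sep} yields a set $W$ with $|W|\le3\gamma\sqrt m$ such that $S=A\cup P(W)$ is balanced.

\paragraph{The part of the separator that is bought.} For $v\in K$ let $\phi(v)=d_K(U\cup Q,v)$. Along a root path of $\Phi$, this function starts at zero and never decreases. For each $w\in W$, take the last vertex of $P_w$ with $\phi\le\rho$, and let $W_0$ be the set of these vertices. Put $A_0=A\cap V(F)$. This defines $B$, with
\[
S_0=A_0\cup\{v\in P(W):\phi(v)\le\rho\}.
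\]
A path $P_w$ with $w\in W_0$ costs at most $\rho\ln(1+2m)$ inside its cell and at most $\rho$ afterwards. Therefore
\begin{equation}\label{eq:B}
c(B)\le|W|\,\rho\,\bigl(1+\ln(1+2m)\bigr).
\end{equation}

The optimum may still cross $S$ outside $S_0$. Call a fragment \emph{leaking} if it contains a vertex of $S\setminus S_0$, and let $L$ be the set of arcs of the leaking fragments. Every vertex of $F$ in $S\setminus S_0$ lies outside $A$, and so belongs to a leaking fragment.

\begin{claim}\label{cl:leak}
Every leaking fragment is light, and $c(L)\le|W|\,\rho\ln(2n)$.
\end{claim}
\begin{proof}
Suppose a fragment with top $q$ contains $v\in S\setminus S_0$. Then $v$ lies on $P_w$ for some $w\in W$, and $\phi(v)>\rho$. So $v\notin U$ and the fragment is light. Consequently $d_K(q,v)<\rho<\phi(v)$.

The part of $P_w$ from $v$ to $w$ belongs to the shortest-path forest grown from $U\cup Q$, so it costs $\phi(w)-\phi(v)$. Hence
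\[
d_K(q,w)<\phi(w)\le d_K(Q_0,w),
\]
that is, $q\in\mathrm{Near}(w)$. Each set $\mathrm{Near}(w)$ has weight at most $\rho\ln(2n)$.
\end{proof}

\paragraph{Ranking the portals.} Every portal is a vertex of $F$. Call it \emph{early} if it lies in $A_0$ or is a centre, and \emph{late} if it lies in $Q$. List the early portals first, in the order $\prec$, and give them the values $a_i=a(x_i)$. Then list the late portals in any order, and let their $a_i$ be the largest finite value of $\sigma$. With these choices $\lambda_1<\lambda_2<\dots<\lambda_\ell$.

It remains to assign sides. Let $F_2$ consist of $L$ and the arcs of $F$ with an end in $V_2$, and let $F_1=L\cup(F\setminus F_2)$. Then $F_j$ contains every arc of $F$ with an end in $V_j$, and
\begin{equation}\label{eq:sum}
c(F_1)+c(F_2)=\opt(I)+c(L).
\end{equation}

\begin{claim}\label{cl:feasible}
The sides can be assigned so that $F_j$ is feasible for $I_j$, for $j=1,2$.
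\end{claim}
\begin{proof}
Let $(t,b')$ be one of the demands to be distributed: a terminal, a scaled pair of $\DD$, or a portal demand. We find a path of $F$ from some vertex $u$ to $t$ with $\sigma'(u)<b'$ that lies entirely in $F_1$ or entirely in $F_2$. For a terminal in $V_j$ the path will lie in $F_j$, and for a terminal in $S$ it will lie in both. The other demands are then assigned to a side that contains their path.

\emph{Case 1: $t$ is in a leaking fragment, or the demand is that of a late portal.} Then the fragment of $t$ is light. So the demand belongs to a terminal or to a late portal. Let $u$ be the top of the fragment if the top is a root of $F$, and the parent of the top otherwise. Thus $u$ is a source of $I$ or an early portal. In both cases $\sigma'(u)$ is finite and smaller than $\lambda_i$ for every late portal $x_i$. If the fragment is leaking, the path from $u$ to $t$ lies in $L$. If it is not, then $t$ is a late portal, hence the top, and the path has at most one arc.

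\emph{Case 2: all other demands.} If $t\in S_0$ and the demand is not a portal demand, let $u=t$. Otherwise let $u$ be the nearest proper ancestor of $t$ in $S_0$, or the root of the tree of $t$ if there is no such ancestor.

No inner vertex of the path from $u$ to $t$ lies in $S_0$. None lies in $S\setminus S_0$ either, since then \eqref{eq:closed} and Claim \ref{cl:leak} would put $t$ in a leaking fragment. So the path has at most one arc, or all its inner vertices lie in one component of $G-S$. In both cases it lies in $F_1$ or in $F_2$. If $t\in V_j$, every arc of the path has an end in $V_j$. If the demand is that of a terminal in $S$, then $t\in S_0$ and the path has no arcs.

We now check the rank. The vertex $u$ lies in $S_0$ or is a root of $F$, so $\sigma'(u)$ is finite. This suffices for a terminal. In the remaining cases, either $b'=Nb$ with $(t,b)\in\DD$, or $t=x_l$ is an early portal and $b'=\lambda_l$. In both, $b'>Na(t)$. If $u$ is a root of $F$, then $\sigma'(u)\le Na(t)<b'$.

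Otherwise $u\in S_0$. Let $x_i$ be the root of its tree in $B$, so that $\sigma'(u)\le\lambda_i$. The vertex $t$ lies in $A$ or in a major fragment, and by \eqref{eq:closed} so does $u$. If $u\in A$, then $x_i=u$. If not, then $u\in U$ and $x_i$ is the centre of its cell. Using \eqref{eq:order}, we see in both cases that $x_i$ is early and $x_i\preceq u\preceq t$. For a pair $(t,b)\in\DD$ this gives
\[
\lambda_i=Na(x_i)+i<N(a(t)+1)\le Nb.
\]
For the portal demand of $t=x_l$, the vertex $u$ is a proper ancestor of $t$. So $x_i\prec x_l$, and $\lambda_i<\lambda_l$.
\end{proof}

The split we have built is admissible. By \eqref{eq:B}, \eqref{eq:sum} and Claims \ref{cl:leak} and \ref{cl:feasible},
\[
c(B)+\opt(I_1)+\opt(I_2)\le\opt(I)+|W|\rho\Lambda\le\Bigl(1+\frac{3\gamma\Lambda}{\sqrt m}\Bigr)\opt(I).
\]
By \eqref{eq:m}, this proves Lemma \ref{lem:main}. \qed

\subsection{Recursive Algorithm}

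The algorithm starts from the ranked instance that represents the input. It does not need to know $F$, because it tries all admissible splits.

\paragraph{Base case.} If the arcs of cost zero form a feasible set, return them. If $|T|\le1$, solve the instance exactly by Lemma \ref{lem:exact}.

\paragraph{Recursive step.} Otherwise, for each admissible split, solve both children recursively and take the union of their solutions with $B$. Return the cheapest set found. By Lemma \ref{lem:sound} it is feasible.

An instance at depth $j$ has at most $(2/3)^jk$ terminals, so the depth is at most $H$. Each level adds at most $4\gamma\sqrt m$ pairs to $\DD$. Hence $|\DD|\le4\gamma\sqrt m\,H\le m$ throughout, by \eqref{eq:m}, and Lemma \ref{lem:main} applies at every recursive step.

We claim that a call at depth $j$ returns cost at most $(1+\frac{\eps}{2H})^{H-j}\opt(I)$. This is clear in the base case. In a recursive step, the split of Lemma \ref{lem:main} and induction give cost at most
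\[
c(B)+\Bigl(1+\frac{\eps}{2H}\Bigr)^{H-j-1}\bigl(\opt(I_1)+\opt(I_2)\bigr)\le\Bigl(1+\frac{\eps}{2H}\Bigr)^{H-j}\opt(I).
\]
The overall ratio is therefore at most $e^{\eps/2}\le1+\eps$.

\paragraph{Run time analysis.} Each call makes $n^{O(m)}$ recursive calls, a base case takes time $3^{m+1}$ times a polynomial, and ranks have $O(H\log n)$ bits. The total time is $n^{O(mH)}=n^{O(\eps^{-2}\log^2n\log^3k)}$ times a polynomial in the input length. This proves Theorem \ref{thm:main}. \qed

\subsection{A Polynomial-Time Algorithm}

To prove Theorem \ref{thm:poly}, we let a fractional solution take the place of the guessed optimum. For $R,T\subseteq V$, let $\lp(R,T)$ be the minimum of $\sum_ec_e\xi_e$ over capacities $\xi\ge0$ that support a unit flow from $R$ to $t$, separately for each $t\in T$. Keep $H$ as above, and now let $m=\lceil(\gamma H\ln(2n))^2\rceil$.

The algorithm is recursive and starts with $R=\{r\}$. If $|T|\le1$ or $\lp(R,T)=0$, shortest paths from $R$ solve the instance at cost at most $\lp(R,T)$. Otherwise let $\xi$ be optimal, let $\omega=\lp(R,T)$, put $\rho=H\omega$, and proceed as follows.
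\begin{enumerate}
\item Compute $A$ and $K$ by Theorem \ref{thm:sep}. In case (i), put $W=\emptyset$ and skip the next step.
\item Let $K_0=\{v\in K:d(R,v)\le\rho\}$, which contains the terminals in $K$. Give $v\in K_0$ the weight $\sum_{e\text{ entering }v}c_e\xi_e$, and compute $Q_0$ by Lemma \ref{lem:net}. Let $\Phi$ be a shortest-path forest of $G[K]$ grown from $Q_0$, and compute $W$ by Theorem \ref{thm:sep}.
\item Put $S=A\cup P(W)$ and
\[
S_0=\{v\in A:d(R,v)\le\rho\}\cup\{v\in P(W):d_K(Q_0,v)\le\rho\}.
\]
Buy a shortest path from $R$ to each vertex of $A\cap S_0$ and to the first vertex of each $P_w$, $w\in W$. Also buy the part of each $P_w$ that lies in $S_0$.
\item Recurse on $(R\cup S_0,T_1)$ and $(R\cup S_0,T_2)$, using the bisection defined by $S$.
\end{enumerate}
Step 3 makes all of $S_0$ reachable from $R$, at cost at most $(\gamma+2\gamma\sqrt m)\rho=O(H^2\log n)\,\omega$.

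\begin{claim}\label{cl:lp}
$\lp(R\cup S_0,T_1)+\lp(R\cup S_0,T_2)\le\frac{H+1}{H-1}\,\omega$.
\end{claim}
\begin{proof}
Let $M=\bigcup_{w\in W}\mathrm{Near}(w)$. Its weight is at most $\gamma\sqrt m\cdot\omega\ln(2n)/m\le\omega/H$. Let $\xi^j$ be $\xi$ restricted to the arcs with head in $V_j\cup M$ and multiplied by $H/(H-1)$. The costs of $\xi^1$ and $\xi^2$ add up to at most $\frac{H+1}{H-1}\omega$. It remains to show that $\xi^j$ is feasible for the $j$th subproblem.

Decompose the unit flow to $t\in T_j$ into paths. Their average cost is at most $\omega$, so the paths of cost at most $\rho$ carry at least $1-1/H$ of the flow. Take such a path, and let $P$ consist of its vertices strictly after its last vertex in $R\cup S_0$. It suffices to prove $P\subseteq V_j\cup M$.

All vertices of $P$ are within distance $\rho$ of $R$, so $P$ avoids $A$. If $P$ avoids $S$, it lies in $V_j$. Otherwise let $v$ be its last vertex in $S$. The vertices after $v$ lie in $V_j$. Moreover $v$ lies on some $P_w$, $w\in W$, and $d_K(Q_0,v)>\rho$. Every vertex $u$ of $P$ up to $v$ lies in $K_0$ and satisfies
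\[
d_K(u,w)\le\rho+d_K(Q_0,w)-d_K(Q_0,v)<d_K(Q_0,w).
\]
Hence $u\in M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
The recursion has $O(k)$ calls and depth at most $H$, and each call takes polynomial time. By Claim \ref{cl:lp}, the LP values on any one level add up to at most $(\frac{H+1}{H-1})^H\le9$ times the original LP value. Each call pays $O(H^2\log n)$ times its own LP value. The total is $O(H^3\log n)$ times the original value.
\end{proof}

\section{Appendix}

In this section all graphs are undirected, and a branching is just a rooted forest. Parents and ancestors refer to the forest under discussion. The \emph{torso} of a bag in a tree decomposition is the subgraph it induces, with its intersection with each neighbouring bag made into a clique. We use the graph minor structure theorem.

\begin{theorem}[\cite{RS}; algorithmic version in \cite{DHK}]\label{thm:rs}
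For every $h$ there is $\kappa\ge1$ such that every $K_h$-minor-free graph has a tree decomposition, computable in polynomial time together with the data below, in which adjacent bags share at most $\kappa$ vertices and every torso $J$ has the following form. There is a set $A$ of at most $\kappa$ vertices with $J-A=G_0\cup G_1\cup\dots\cup G_q$ and $q\le\kappa$, where:
\begin{itemize}
\item $G_0$ is embedded in a surface of Euler genus at most $\kappa$;
\item the \emph{vortices} $G_1,\dots,G_q$ are vertex-disjoint, and are assigned disjoint discs whose interiors avoid $G_0$;
\item for $i\ge1$, the boundary of the disc of $G_i$ meets $G_0$ exactly in the \emph{boundary vertices} $V(G_0)\cap V(G_i)$, say $u_1,\dots,u_l$ in this order, and $G_i$ has a path decomposition $(X_{u_1},\dots,X_{u_l})$ with $u_j\in X_{u_j}$ and $|X_{u_j}|\le\kappa$.
\end{itemize}
\end{theorem}

We also use that an $s$-vertex graph of Euler genus at most $\kappa$ has a tree decomposition of width $O(\sqrt s)$, computable in polynomial time, where the constant depends on $\kappa$ \cite{AST}.

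\begin{proof}[Proof of Theorem \ref{thm:sep}]
Take the decomposition of Theorem \ref{thm:rs}. Like any tree decomposition, it has a bag $Z$ that is balanced for $T$. Let $J$ be the torso of $Z$, and let $A$ be its set from Theorem \ref{thm:rs}. The neighbourhood of each component of $G-Z$ is a clique of $J$ with at most $\kappa$ vertices.

Assume that (i) fails. Let $K$ be the component of $G-A$ that contains more than half of $T$, and let $\Phi$ be a spanning branching of $G[K]$ with $\mu$ trees. Since $Z$ is balanced, $K\cap Z\ne\emptyset$.

\emph{Step 1: a forest in the torso.} Define a rooted forest $\Phi'$ on $K\cap Z$. The parent of $v$ is its nearest proper $\Phi$-ancestor in $Z$, if there is one. These two vertices are adjacent in $G$ or have neighbours in a common component of $G-Z$, so they are adjacent in $J$.

A tree of $\Phi$ with its root in $Z$ gives one tree of $\Phi'$. A tree with its root in a component of $G-Z$ gives at most $\kappa$ trees, because their roots are neighbours of that component. So $\Phi'$ has at most $\kappa\mu$ trees.

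\emph{Step 2: a forest on the surface.} In the disc of each vortex, add a \emph{hub} adjacent to all boundary vertices of the vortex, and add the edges $u_ju_{j+1}$ for $j<l$. Add further vertices and edges to obtain a connected triangulation $\Delta\supseteq G_0$ of the surface, allowing parallel edges. Define a rooted spanning forest $\Psi$ of $\Delta$ as follows.
\begin{itemize}
\item Each hub is a root, and each boundary vertex is a child of its hub.
\item Every other vertex of $V(G_0)\cap K$ keeps its $\Phi'$-parent, or is a root if it has none. Such a vertex is in no vortex, so the edge to its parent belongs to $G_0$.
\item The remaining vertices are attached by a search in $\Delta$ from those already placed. This creates no new roots.
\end{itemize}
The forest $\Psi$ has $\nu\le\kappa\mu+\kappa$ trees.

For a vertex $v$ of $\Delta$, let $\beta(v)$ consist of the vertices of $G_0$ on its $\Psi$-root path, together with $X_u$ if that path contains a boundary vertex $u$. There is at most one such $u$. The non-boundary vertices of $K$ on this path lie on one root path of $\Phi$. Hence $\beta(v)\cap K$ is covered by $\kappa+1$ root paths of $\Phi$. For a face $f$ of $\Delta$, let $\beta(f)$ be the union of $\beta(v)$ over its corners.

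\emph{Step 3: the dual graph.} Let $\Delta^*$ have the faces of $\Delta$ as vertices, with one edge dual to each edge of $\Delta$ outside $\Psi$. It is embedded in the same surface. It is connected, since removing a forest does not disconnect a surface. Euler's formula gives $|E(\Delta^*)|-|V(\Delta^*)|\le\nu+\kappa$.

Repeatedly delete vertices of degree one and suppress vertices of degree two. This leaves a single vertex or a multigraph of minimum degree at least three, so at most $2(\nu+\kappa)$ vertices remain. Undoing these operations cannot raise the treewidth above the larger of $2$ and its current value. Thus $\Delta^*$ has a tree decomposition of width $O(\sqrt\mu)$.

We claim that for each $x\in V(J-A)$ the faces $f$ with $x\in\beta(f)$ form a nonempty connected set in $\Delta^*$. For $v\in V(\Delta)$, let $\mathcal F(v)$ be the set of faces incident with the subtree of $\Psi$ rooted at $v$. A closed curve running closely around this subtree visits exactly these faces. The only edge of $\Psi$ that it can cross is the parent edge of $v$, and it crosses that edge at most once. So $\mathcal F(v)$ is connected in $\Delta^*$.

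If $x$ is in no vortex, the set in question is $\mathcal F(x)$. If $x$ is in a vortex, it is the union of the sets $\mathcal F(u_j)$ with $x\in X_{u_j}$. These indices $j$ form an interval, and $\mathcal F(u_j)$ meets $\mathcal F(u_{j+1})$ in a face at the edge $u_ju_{j+1}$. This proves the claim.

Moreover, both ends of any edge of $J-A$ lie in a common set $\beta(f)$. For an edge of $G_0$, take a face incident with it. For a vortex edge inside $X_u$, take a face incident with $u$.

\emph{Step 4: the separator.} In the tree decomposition of $\Delta^*$, replace each bag by the union of $A$ and the sets $\beta(f)$ of its faces. By Step 3 this is a tree decomposition of $J$. The intersection of each bag with $K$ is covered by $O(\sqrt\mu)$ root paths of $\Phi$.

Assign each terminal in $Z$ to a node whose bag contains it. Assign each component of $G-Z$, with its terminals, to a node whose bag contains its neighbourhood. Such a node exists because the neighbourhood is a clique of $J$. Choose a node whose removal leaves subtrees with at most $|T|/2$ assigned terminals each, and let $Y$ be its bag.

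A component of $G-Y$ is either a component of $G-Z$ assigned to this node, or has all its terminals assigned within one of those subtrees. So $Y$ is balanced. The components of $G-A$ other than $K$ contain fewer than $|T|/2$ terminals, so $A\cup(Y\cap K)$ is balanced as well.

Let $W$ be the set of last vertices of $O(\sqrt\mu)$ root paths of $\Phi$ that cover $Y\cap K$. Then $A\cup P(W)$ is balanced. Every step takes polynomial time.
\end{proof}

\end{document}
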